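# Discrete Curvature and the Free Energy of the Planar Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the exact solution of the two-dimensional Ising model is a lower bound for every planar ferromagnet. For any planar graph, any positive interaction constants and any elliptic modulus, the logarithm of the partition function is at least Baxter's local expression. The difference controls the square of the curvature of the associated discrete Riemann surface. On periodic graphs, equality characterises flatness. In particular, at every temperature, the hexagonal, square and triangular lattices have the smallest partition function per site among large planar graphs of the same average degree. The proof rests on the positivity of the Gelfand–Tsetlin basis.

**Contents.** 1. Introduction. 2. Massive Conformal Structures. 3. Positivity. 4. Flatness.

## 1. Introduction

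This article gives a variational characterisation of the flat discrete Riemann surfaces of Mercat [Mer], at the critical temperature and away from it.

The simplest case needs no geometry. We call free energy the logarithm of the partition function, without the factor $-T$. Onsager [Ons] found the free energy per site of the square lattice with interaction constant $K$:
$$\varphi_4(K)=\log 2+\frac1{8\pi^2}\iint_{[0,2\pi]^2}\log\bigl(\cosh^22K-\sinh 2K\,(\cos x+\cos y)\bigr)\,dx\,dy .$$
We show that **every connected planar graph with $V$ vertices and at least $2V-2$ edges satisfies**
$$Z\ \ge\ 2\,e^{(V-1)\varphi_4(K)}\qquad\text{for all }K>0. \tag{1.1}$$

In [Mer], a family of interaction constants is read as a discrete conformal structure. Each edge becomes a lozenge, and the lozenges form a surface with conic singularities. For the standard lattices, this surface is flat exactly at the critical point. The last section of that paper, which reports work of Bennequin, introduces elliptic angles to describe the other temperatures.

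The flat structures are Baxter's $Z$-invariant models [Bax78] on isoradial graphs, and much is now known about them. Their free energy is a sum of local terms, as Boutillier, de Tilière and Raschel [BdTR] proved by a method of Kenyon [Ken02]. Their critical scaling limit is universal [CS]. However, flatness is not necessary for criticality [CDC, Che]. This leaves the question of what singles out the flat structures among all planar Ising models, and of what their curvature measures.

Theorem 1 answers it. The local formula remains true on every planar graph as an inequality, and curvature forces a quantitative gain in free energy. No periodicity, bound on the degrees or bound on the angles is assumed, and the inequality holds at finite size.

The closest general bound that we know is Ruozzi's theorem [Ruo], which says that the Bethe approximation is a lower bound for ferromagnets on arbitrary graphs; see also [Csi]. Its extremal objects are trees, and it is not sharp on two-dimensional lattices. Theorem 1 is the sharp planar counterpart. Kenyon and Okounkov [KO] found an extremal property of isoradial dimers among Harnack curves with given boundary data. Kenyon [Ken96] raised the related extremal question for spanning trees of planar graphs.

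The idea of the proof is to take $2N$ copies of the model. By Kaufman's spinor analysis [Kau], their transfer matrix dominates an element of a general linear group, acting in a large irreducible representation. In the Gelfand–Tsetlin basis, each edge acts by a matrix with non-negative entries. A single basis vector therefore gives a lower bound which is a product over the edges. As $N\to\infty$, we choose the vector whose labels form the equidistant spectrum of the corner transfer matrix [Bax, PKL]. The product then becomes Baxter's formula. At a conic singularity this choice is not stationary, and moving the labels improves the bound.

Sect. 2 contains the definitions and the main theorem. Sect. 3 proves a general inequality for transfer matrices. Sect. 4 deduces the theorem and its consequences for periodic graphs and regular lattices.

## 2. Massive Conformal Structures

### 2.1. First definitions

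Let $\Gamma$ be a finite connected graph drawn on the sphere, with $V$ vertices, $E$ edges and $F$ faces. Loops and multiple edges are allowed. Given constants $K_e>0$, put
$$Z=\sum_{\sigma\in\{\pm1\}^V}\exp\sum_{e=(v,v')}K_e\sigma_v\sigma_{v'},\qquad \rho_e=\sinh 2K_e .$$
The dual graph $\Gamma^*$ carries the constants $K_e^*$ defined by $\sinh 2K_e^*=1/\rho_e$.

Fix a **modulus** $k\in(0,\infty)$. As in [Mer, Sect. 4.5], the massless case is $k=1$. Define
$$u_k(\rho)=\int_0^\rho\frac{dx}{\sqrt{(1+x^2)(1+k^2x^2)}},\qquad I_k=u_k(\infty),\qquad \theta_k(\rho)=\pi\,\frac{u_k(\rho)}{I_k}.$$
Thus $\theta_1(\rho)=2\arctan\rho$. The substitution $x\mapsto1/x$ gives
$$\theta_{1/k}(1/\rho)=\pi-\theta_k(\rho).\tag{2.1}$$

To an edge $e$ we attach a lozenge with angle $\theta_e=\theta_k(\rho_e)$ at the two ends of $e$, and angle $\pi-\theta_e$ at the two adjacent faces. Let $x$ be a vertex or a face. Its **conic angle** $\Theta(x)$ is the sum of the $\deg x$ angles at $x$. We write $\varepsilon(x)\in(0,1)$ for the number such that the largest of these angles is $(1-\varepsilon(x))\pi$.

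We call $x$ **ordinary** if it is incident to at least one edge, and to no loop or bridge. The same definitions apply to cellular decompositions of the plane. Such a decomposition is **flat** for the modulus $k$ if all its conic angles equal $2\pi$.

### 2.2. The local free energy

For $k<1$, let $\operatorname{sc}$ and $\operatorname{dn}$ be the Jacobi functions with complementary modulus $k$. Their quarter periods are $I=I_k$ and $I'=\int_0^{\pi/2}(1-k^2\sin^2\phi)^{-1/2}d\phi$, and $\rho=\operatorname{sc}u_k(\rho)$. Put
$$L=L_k=L_{1/k}=\pi I/I',\qquad L_1=0 .$$
With $\theta=\theta_k(\rho)$, define
$$p_k(\rho)=\sum_{n\in\mathbb Z}\Bigl[\tanh\Bigl(Ln+\frac{L\theta}{2\pi}\Bigr)-\tanh (Ln)\Bigr]\qquad(k<1).\tag{2.2}$$
For the other moduli, put $p_1(\rho)=\theta/\pi$, and $p_k(\rho)=1-p_{1/k}(1/\rho)$ if $k>1$.

The function $p_k$ increases from $0$ to $1$. Its derivative in $\theta$ is a Riemann sum, which is at most $(2+L)/2\pi$ and tends to $1/\pi$ as $L\to0$. Hence the **edge** and **vertex free energies**
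$$f_k(\rho)=\frac12\int_0^\rho p_k(x)\,\frac{dx}{x},\qquad a_k=\lim_{K\to\infty}\bigl(K-f_k(\sinh2K)\bigr)\tag{2.3}$$
are finite and continuous in $k$, including at $k=1$. They satisfy
$$\tfrac12\log2\rho+f_{1/k}(1/\rho)=f_k(\rho)+a_k,\qquad a_k+a_{1/k}=\log2 .\tag{2.4}$$
Indeed, the two sides of the first identity have the same derivative, and their difference vanishes at infinity. The second identity follows by adding the first to its dual.

The following known result will be used only to show that our bound is sharp.

**Baxter's formula** ([Bax78]; [BdTR, Theorem 3]). *Consider a doubly periodic model which is flat for the modulus $k$. Suppose that a fundamental domain has $V_1$ vertices and edge set $E_1$. Then the free energy per fundamental domain is*
$$V_1a_k+\sum_{e\in E_1}f_k(\rho_e).\tag{2.5}$$

Here is the translation of notations. Gluing the lozenges of a flat model gives a periodic isoradial graph. For $k<1$, the formula of [BdTR] becomes (2.5) after an integration by parts, with a function written there as $2H(2u)$ in place of $p_k$. That function is the primitive of $\frac{2I'}\pi\operatorname{dn}^2u+\text{const}$ which equals $0$ at $u=0$ and $1$ at $u=I$. The series (2.2) has the same description, because its $u$-derivative is elliptic with the same periods and the same principal part at its pole. The case $k>1$ follows by duality, and $k=1$ by continuity.

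**Remark 1.** For the isotropic square lattice at low temperature, $\theta=\pi/2$ and $k=\rho^{-2}$. One finds $p_k=\frac12+(1-k)I'/\pi$. By Landen's transformation, $\partial f_k/\partial K=p_k\coth2K$ is then Onsager's nearest-neighbour correlation.

### 2.3. The excess

**Definition 1.** The **excess** of $\Gamma$ for the modulus $k$ is
$$\mathcal E_k(\Gamma)=\log\frac Z2-(V-1)\,a_k-\sum_e f_k(\rho_e).$$

**Theorem 1.** *For every finite connected graph on the sphere, all positive interaction constants and every $k>0$,*
$$\mathcal E_k(\Gamma)\ \ge\ c_k\sum_{x}\frac{\varepsilon(x)}{\deg x}\,\bigl(\Theta(x)-2\pi\bigr)^2\ \ge\ 0 .$$
*The sum runs over the ordinary vertices and faces. One may take $c_k=\dfrac{e^{-2-4L}}{3072\,\pi^2(4+L)}$.*

The modulus is free: it need not be related to the constants $K_e$. The one-point graph has zero excess, so the additive normalisation is optimal. We have not tried to optimise $c_k$.

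**Lemma 1.**

1. $\mathcal E_k(\Gamma)=\mathcal E_{1/k}(\Gamma^*)$.
2. *The excess is additive when two graphs are glued at one vertex.*
3. *Let $K_e\to\infty$ on a forest, and $K_e\to0$ on a disjoint set of edges whose removal leaves $\Gamma$ connected. Then the excess tends to that of the graph obtained by contracting the forest and deleting the second set.*

Kramers–Wannier duality reads $Z_\Gamma=2^{V-1-E/2}Z_{\Gamma^*}\prod_e\rho_e^{1/2}$. Together with (2.4) and $E-V+1=F-1$, it gives the first point. Under gluing, $Z/2$ is multiplicative and $V-1$ is additive. The last point follows from $f_k(0)=0$ and the definition of $a_k$. $\Box$

## 3. Positivity

### 3.1. Transfer matrices

On the state space $(\mathbb C^2)^{\otimes m}$ of $m$ spins, put
$$X_{2i-1}=\sigma^x_i,\qquad X_{2i}=\sigma_i^z\sigma_{i+1}^z .$$
A **gate** is an operator $e^{KX_j}$ with $K>0$ and $1\le j<2m$. Let $T$ be a finite product of gates.

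Let $J_j^+$ and $J_j^-$ be the matrix units in positions $(j,j+1)$ and $(j+1,j)$. Replacing each gate $e^{KX_j}$ of $T$ by $\exp 2K(J_j^++J_j^-)$ defines a matrix $g\in GL_{2m}$. All norms below are operator norms.

**Lemma 2.** *For every $d$, $\|\wedge^dg\|\le\|T\|^2$.*

The Jordan–Wigner transformation gives anticommuting Hermitian involutions $\gamma_1,\dots,\gamma_{2m}$ with $X_j=i\gamma_j\gamma_{j+1}$. Put $\psi_j=(-i)^j\gamma_j$. Then
$$[X_j,\psi_j]=2\psi_{j+1},\qquad[X_j,\psi_{j+1}]=2\psi_j,$$
and $X_j$ commutes with the other $\psi$'s.

Conjugation by $T$ therefore acts as $g$ on the span of the $\psi_j$, and as $\wedge^dg$ on their antisymmetrised products of degree $d$. The ordered products are orthonormal for the normalised trace. Hence $\|\wedge^dg\|\le\|T\|\,\|T^{-1}\|$.

The unitary $U=\gamma_1\gamma_3\cdots\gamma_{2m-1}$ anticommutes with every $X_j$. So $T^{-1}=UT^*U^{-1}$ has the same norm as $T$. $\Box$

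### 3.2. The Gelfand–Tsetlin basis

We recall the formulae of [GT] in the form of [Mol, Theorem 2.3]. An irreducible polynomial representation of a general linear group has a basis indexed by **patterns**. These are triangular arrays of integers whose $j$-th row has $j$ entries, whose rows interlace,
$$\lambda_{j+1,i}\ge\lambda_{j,i}\ge\lambda_{j+1,i+1},$$
and whose top row is the highest weight.

The operators $J_j^\pm$ change only row $j$. Call this row $\lambda$, and let $\lambda^\pm$ be the rows $j\pm1$. Put
$$l_i=\lambda_i-i+1,\qquad Q_\pm(x)=\prod_i(x-\lambda_i^\pm+i-1),\qquad|\lambda|=\sum_i\lambda_i .$$
Then
$$J_j^\pm|\lambda\rangle=\mp\sum_i\frac{Q_\pm(l_i)}{\prod_{i'\ne i}(l_i-l_{i'})}\,|\lambda\pm\delta_i\rangle,\tag{3.1}$$
where arrays that are not patterns are omitted. The commutator $[J_j^+,J_j^-]$ is diagonal, with eigenvalue $2|\lambda|-|\lambda^+|-|\lambda^-|$.

By interlacing, the denominator in (3.1) has sign $(-1)^{i-1}$. When they are non-zero, $Q_+(l_i)$ has sign $(-1)^i$ and $Q_-(l_i)$ has sign $(-1)^{i-1}$. Thus **all the entries of $J_j^\pm$ are non-negative**.

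Product formulae for the powers of these operators go back to [GG]. We prove the ones we need.

**Lemma 3.** *Let $\lambda\le\nu$ coordinatewise be two admissible values of row $j$, the other rows being fixed. Put $n_i=\nu_i-i+1$, $d=|\nu|-|\lambda|$ and $\Delta(l)=\prod_{i<i'}(l_i-l_{i'})$. The matrix entries from $\lambda$ to $\nu$ and from $\nu$ to $\lambda$ are*
$$\Bigl(\frac{(J_j^+)^d}{d!}\Bigr)_{\nu\lambda}=\frac{\Delta(n)}{\Delta(l)}\prod_i\prod_{x=l_i}^{n_i-1}\frac{|Q_+(x)|}{\prod_{i'}|x+1-l_{i'}|},$$
$$\Bigl(\frac{(J_j^-)^d}{d!}\Bigr)_{\lambda\nu}=\frac{\Delta(l)}{\Delta(n)}\prod_i\prod_{x=l_i+1}^{n_i}\frac{|Q_-(x)|}{\prod_{i'}|x-1-n_{i'}|}.$$

By interlacing, the intervals $[l_i,n_i]$ are disjoint and no factor vanishes. We argue by induction on $d$.

Take the first right-hand side at $\nu-\delta_i$ and multiply it by the entry of $J_j^+$ leading to $\nu$. The result is the right-hand side at $\nu$, multiplied by
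$$\frac{\prod_{i'}(n_i-l_{i'})}{\prod_{i'\ne i}(n_i-n_{i'})}\ \ge 0 .$$
This factor vanishes when $\nu_i=\lambda_i$. These factors are the residues of $\prod_i(x-l_i)/(x-n_i)$, so their sum is $d$, as required. The second formula is proved in the same way, with $l$ and $n$ exchanged. $\Box$

### 3.3. Continuous limit

Integrals without limits are taken over $(0,1)$, and relations between functions hold almost everywhere. We use the finite Hilbert transform
$$\mathcal H\phi(t)=\text{p.v.}\int_0^1\frac{\phi(t')}{t-t'}\,dt' .$$
It is bounded and antisymmetric on $L^2(0,1)$.

**Definition 2.** A **profile** is a sequence $(h_0,\dots,h_{2m})$ of non-decreasing functions on $(0,1)$, such that $h_j$ takes values in $\frac j2+\mathbb Z$ and $|h_{j+1}-h_j|=\frac12$.

A **move** for the gate $e^{KX_j}$ replaces $h_j$ by a function $h_j'$, through an intermediate function $c\le\min(h_j,h_j')$. Both $h_j'$ and $c$ must form profiles with the remaining functions. The differences $\chi=h_j-c$ and $\chi'=h_j'-c$ are then indicator functions. The **action** of the move is
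$$\begin{aligned}\mathcal S={}&\log\sinh2K\int(\chi+\chi')+\log\cosh2K\int(h_{j+1}+h_{j-1}-h_j-h_j')\\&+\int\chi\,\mathcal H(h_{j+1}-h_j)+\int\chi'\,\mathcal H(h_{j-1}-h_j').\end{aligned}\tag{3.2}$$

**Proposition 1.** *Start from a profile and perform one move for each gate of $T$, in order. If the final profile equals the initial one, then the total action is at most $2\log\|T\|$.*

*Reduction to bounded profiles.* For an integer $R$, truncate the integer-valued functions at $\pm R$ and the others at $\pm(R+\frac12)$. This preserves profiles and moves. The differences occurring in (3.2) are bounded and converge pointwise as $R\to\infty$. They therefore converge in $L^2$, and the actions converge. So we may assume that the functions are truncated.

*From profiles to patterns.* We extend each profile by $2R$ terms on both sides. For $1\le i\le2R$, let $h_{-i}$ be $h_0+\frac i2$ truncated at $\pm(R-\frac i2)$, and do the same beyond $h_{2m}$. The extended sequence satisfies the conditions of a profile, and it begins and ends with the zero function. The added terms are not affected by the moves.

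Renumber the terms from $0$ to $2M$, where $M=m+2R$. Extend $g$ by the identity on the added coordinates. Lemma 2 remains true for the extended matrix.

Now $|h_j|\le j/2$, so $h_j+j/2$ is the counting function of a multiset of $j$ points of $[0,1]$. The sum of these points is $j/2-\int h_j$. The monic polynomial $P_{h_j}$ which has them as roots satisfies
$$\log|P_{h_j}(t)|=\mathcal Hh_j(t)+\tfrac j2\log t(1-t).\tag{3.3}$$
Both facts are checked on a single point and follow by addition.

The condition $|h_{j+1}-h_j|=\frac12$ says that these multisets interlace. Multiply the points by $N$ and take integer parts. We get patterns for the representation $\pi_N$ of $GL_{2M}$ with highest weight $(N^M,0^M)$.

This representation is contained in $(\wedge^M\mathbb C^{2M})^{\otimes N}$. By Lemma 2, the spectral radius of $\pi_N(g)$ is at most $\|T\|^{2N}$. The matrix $\pi_N(g)$ is a product of non-negative matrices, one for each gate, and a diagonal entry of a non-negative matrix is at most its spectral radius. Hence **the product of the entries of the gates along our closed sequence of patterns is at most $\|T\|^{2N}$**.

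*One gate.* With $\tau=\tanh2K$, the Gauss decomposition in $SL_2$ is
$$e^{2K(J_j^++J_j^-)}=e^{\tau J_j^-}\,(\cosh2K)^{[J_j^+,J_j^-]}\,e^{\tau J_j^+}.$$
Let $\lambda,\lambda',\nu$ be the rows obtained from $h_j,h_j',c$. Then $\nu\ge\lambda$ and $\nu\ge\lambda'$. By positivity, the entry from $\lambda$ to $\lambda'$ is at least the single term passing through $\nu$, which Lemma 3 computes.

The logarithms of the Vandermonde factors are $O(\log N)$. After rescaling, the variable $x$ runs over $\{\chi=1\}$ in the first product of the lemma and over $\{\chi'=1\}$ in the second. The corresponding fractions have degrees $+1$ and $-1$ in $x$. By Stirling's formula, the logarithm of our term is
$$(|\lambda'|-|\lambda|)\log N+N\mathcal S'+O(\log N),$$
where
$$\begin{aligned}\mathcal S'={}&\log\tau\int(\chi+\chi')+\log\cosh2K\int(h_{j+1}+h_{j-1}-2c)\\&+\int\chi\log\Bigl|\frac{P_{h_{j+1}}}{P_{h_j}}\Bigr|+\int\chi'\log\Bigl|\frac{P_{h_{j-1}}}{P_c}\Bigr| .\end{aligned}$$
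Using (3.3) and $\int\chi'\mathcal H\chi'=0$, we find
$$\mathcal S'=\mathcal S+\frac12\int(h_j-h_j')\log t(1-t).$$
Along a closed sequence, the last integral sums to zero, and so does $|\lambda'|-|\lambda|$. Divide by $N$ and let $N\to\infty$. $\Box$

## 4. Flatness

Until the end of Sect. 4.3 we assume $k\neq1$. Both sides of the inequality of Theorem 1 are continuous in $k$, so the massless case will follow.

### 4.1. The periodic profile

We use the coordinate $y=\log\frac t{1-t}$, so that $t=\frac12(1+\tanh\frac y2)$. Put
$$\varsigma_k=-\operatorname{sign}\sin(\pi y/L)\quad(k<1),\qquad\varsigma_k=-\varsigma_{1/k}\quad(k>1).$$
The function $\varsigma=\varsigma_k$ is odd in $y$, so $\int\varsigma=0$.

Let $\beta$ be an integer-valued function which jumps by one exactly where $\varsigma$ passes from $+1$ to $-1$. Then $\alpha=\beta+\varsigma/2$ jumps by one exactly where $\varsigma$ passes from $-1$ to $+1$. The **periodic profile** is
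$$h_j=\beta\ \ (j\text{ even}),\qquad h_j=\alpha\ \ (j\text{ odd}).$$

In the coordinate $y$, the set $\{\varsigma_k=-1\}$ is a union of intervals of length $L$. Let $\chi_{k,\rho}$ be the indicator of their initial parts of length $L\theta_k(\rho)/\pi$.

**Lemma 4.** $\displaystyle\int\chi_{k,\rho}\,\bigl(\log\rho+\tfrac12\mathcal H\varsigma_k\bigr)=f_k(\rho)$.

We first show that, for $k<1$,
$$-\tfrac12\mathcal H\varsigma=\log|\operatorname{sc}(Iy/L)|.\tag{4.1}$$
The map $z=1/(1+e^{-w})$ sends the strip $0<\operatorname{Im}w<2\pi$ conformally onto the complement of $[0,1]$ in the Riemann sphere. It sends $i\pi$ to $\infty$.

The function $\operatorname{sc}$ maps the rectangle $(0,I)\times(0,I')$ onto the first quadrant. By reflection, $\Psi(w)=-i\operatorname{sc}(Iw/L)$ has positive real part on the whole strip. Moreover $\Psi(i\pi)=1$. The argument of $\Psi$ is $\pi\varsigma/2$ on the lower side of the strip and $-\pi\varsigma/2$ on the upper side.

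The Cauchy integral $-\frac12\int\varsigma(t)\,dt/(z-t)$ also vanishes at infinity, and its imaginary part is bounded and has the same boundary values. It therefore equals $\log\Psi$. Taking real parts on the boundary gives (4.1).

For any $k\ne1$, put $r=\exp(-\frac12\mathcal H\varsigma_k)$. On each interval where $\varsigma_k=-1$, the function $r$ increases from $0$ to $\infty$. It takes the value $x$ at distance $L\theta_k(x)/\pi$ from the left end. This follows from (4.1), together with (2.1) when $k>1$. Hence $\chi_{k,x}$ is the indicator of $\{\varsigma_k=-1,\ r<x\}$.

The $dt$-measure of this set is $p_k(x)/2$. For $k<1$, this is the definition (2.2). For $k>1$, its complement in $\{\varsigma_k=-1\}$ is the mirror image of the corresponding set for $(1/k,1/x)$. Therefore the integral in the lemma is
$$\int_{\{\varsigma_k=-1\}}\log^+\frac\rho r\,dt=\int_0^\rho\frac{p_k(x)}2\,\frac{dx}x=f_k(\rho).\qquad\Box$$

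Now consider a rectangular grid $G$ with $m$ columns and arbitrary positive constants. Read it row by row. A horizontal edge gives a gate $e^{K_eX_{2i}}$. A vertical edge gives $(2\rho_e)^{1/2}$ times a gate $e^{K_e^*X_{2i-1}}$. Let $T$ be the product of the gates. Its entries in the spin basis are non-negative, so their sum is at least $\|T\|$. Hence
$$\log Z\ge\log\|T\|+\sum_{e\text{ vertical}}\tfrac12\log2\rho_e .\tag{4.2}$$

Each gate has a **standard move**, which leaves the periodic profile unchanged. Its intermediate function is obtained by delaying the jumps of $h_j$, and Lemma 4 gives its action.

- For a horizontal edge, take $c=\beta-\chi_e$, where $\chi_e=\chi_{k,\rho_e}$. Since $h_{j\pm1}-h_j=\varsigma_k/2$, the action is $2f_k(\rho_e)$.
- For a vertical edge, take $c=\alpha-\chi_e^*$, where $\chi_e^*=\chi_{1/k,1/\rho_e}$. Since $h_{j\pm1}-h_j=\varsigma_{1/k}/2$, the action is $2f_{1/k}(1/\rho_e)$.

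Let $\mathcal S_0$ be the total action of the standard moves. The number of vertical edges is the number of vertices minus $m$. Combining (4.2), (2.4) and Proposition 1, we obtain the following.

**Proposition 2.** *For every closed sequence of moves on $G$, with total action $\mathcal S_{\rm tot}$,*
$$\mathcal E_k(G)\ \ge\ \tfrac12(\mathcal S_{\rm tot}-\mathcal S_0)-\log2-(m-1)a_k .$$

The loss in this bound does not depend on the height of the grid or on its constants.

### 4.2. Moving the jumps

The jumps of $\alpha$ are at the points $y_n=y_0+2nL$, with $y_0\in\{0,L\}$. Displacing some of them replaces $\alpha$ by $\alpha-\eta$. Here $\eta=1$ on the intervals swept to the right, $\eta=-1$ on those swept to the left, and $\eta=0$ elsewhere. If the displacements are smaller than $L$, then $\alpha-\eta$ is non-decreasing and still differs from $\beta$ by $\pm\frac12$.

**Lemma 5.** *Let $\kappa$ be a step function which is $2L$-periodic in $y$, with mean $\bar\kappa$ over a period. Suppose that its absolute value and its oscillation are at most $D$. Suppose also that it is constant on the intervals $|y-y_n|<\varepsilon L$, where $0<\varepsilon<1$. Then, for every constant $C$, one can displace finitely many jumps by less than $\varepsilon L$ so that*
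$$\int\eta\,(C+\mathcal H\kappa)\ \ge\ \frac{e^{-2-4L}}{32(4+L)}\,\frac{\varepsilon\bar\kappa^2}{D}.$$

In the coordinate $y$,
$$\mathcal H\kappa(y)=\frac12\,\text{p.v.}\int_{\mathbb R}\kappa(y')\Bigl(\coth\frac{y-y'}2+\tanh\frac{y'}2\Bigr)dy' .$$
Put $\Phi=C+\mathcal H\kappa$. To compute $\Phi(y+2L)-\Phi(y)$, restrict the integral to a long interval and shift $y'$ by one period. Only one period at each end remains, and there the hyperbolic cotangent tends to $\pm1$. This gives
$$\Phi(y+2L)-\Phi(y)=2L\bar\kappa .\tag{4.3}$$

Let $\kappa_0$ be the value of $\kappa$ near the points $y_n$. Since $\mathcal H1=y$, for $|y-y_n|\le\varepsilon L/2$ we have
$$|\Phi'(y)|=\Bigl|\kappa_0-\int_{\mathbb R}\frac{\kappa(y')-\kappa_0}{4\sinh^2\frac{y-y'}2}\,dy'\Bigr|\le D+\frac{4D}{\varepsilon L}.$$
Put $\delta=\dfrac{\varepsilon L|\bar\kappa|}{2D(4+L)}\le\dfrac{\varepsilon L}8$. Within distance $\delta$ of $y_n$, the function $\Phi$ differs from $\Phi(y_n)$ by at most $|\bar\kappa|/2$.

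Let $n_0=\lceil1/L\rceil$. For each integer $n\in[n_0/2,n_0]$, (4.3) shows that $|\Phi|\ge|\bar\kappa|$ at one of the points $y_n,y_{-n}$. Move that jump by $\delta$, to the right if $\Phi$ is positive there and to the left otherwise.

At least $1/(2L)$ jumps are moved. On the swept intervals, $\eta\Phi\ge|\bar\kappa|/2$. These intervals lie in $|y|\le2+4L$, where $dt/dy\ge\frac14e^{-2-4L}$. So the integral is at least
$$\frac1{2L}\cdot\frac{|\bar\kappa|}2\cdot\delta\cdot\frac14e^{-2-4L},$$
which is the stated bound. $\Box$

### 4.3. Proof of Theorem 1

Let $S$ be a set of pairwise non-adjacent ordinary vertices of $\Gamma$, possibly empty. Each of them has degree at least two.

*A grid model of $\Gamma$.* Draw each vertex outside $S$ as a small rectangle. Draw each vertex of $S$ as a short vertical segment, with one edge leaving vertically from each end and the others leaving horizontally from distinct points. Draw the edges as disjoint polygonal arcs parallel to the axes. We may take this drawing to be a subgraph of the interior of a fine grid, with the segments far from each other. Let $m$ be the number of columns.

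Mark one grid edge on each arc. If the arc touches a segment, mark the edge which touches it. Removing the marked edges from the drawing leaves one connected piece for each vertex of $\Gamma$. Choose a spanning tree in each piece. Since the grid minus the segments is connected, the trees of the vertices outside $S$ can be enlarged to cover all the remaining sites.

Now contract the trees, keep the marked edges with their constants $K_e$, and delete all the other edges. The result is $\Gamma$.

Stack $n$ copies of this grid vertically. Between consecutive copies, contract one vertical edge and delete the others. In the resulting tall grid $G$, give the constant $1/s$ to the edges to be contracted and the constant $s$ to the edges to be deleted. By Lemma 1,
$$\mathcal E_k(G)\longrightarrow n\,\mathcal E_k(\Gamma)\qquad(s\to0).\tag{4.4}$$

*The moves near a vertex $v\in S$.* Suppose that the segment of $v$ lies in column $i$. We modify the standard moves so that $h_{2i-1}$ becomes $\alpha-\eta$ at the marked edge below the segment, and returns to $\alpha$ at the marked edge above it. The jumps are displaced by less than $\varepsilon(v)L$. For all the marked edges at $v$, we keep the standard intermediate functions $c$.

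Let us check that these moves are admissible. Let $e$ be an edge at $v$. Within distance $\varepsilon(v)L$ of a jump of $\alpha$, we have
$$\chi_e=0,\qquad \chi_e^*=\tfrac12(1+\varsigma).\tag{4.5}$$
For a horizontal edge, $c=\beta$ on the support of $\eta$, so $c$ is compatible with $\alpha-\eta$. For a vertical edge, $\chi_e^*-\eta$ is an indicator function, so $c\le\alpha-\eta$.

The only other gates which involve the modified function are those of the vertical edges of the segment and of the deleted horizontal edges touching it. Their parameters, $K^*$ and $K$ respectively, tend to zero with $s$. For these gates we take $\chi=\chi'=0$. Their actions then tend to zero, as do their standard actions.

*The change of action.* By (3.2) and the antisymmetry of $\mathcal H$, the action of a horizontal marked edge at $v$ changes by
$$\int\eta\,\bigl(\mathcal H\chi_e-\log\cosh2K_e\bigr).$$
For each of the two vertical marked edges, one of $\chi,\chi'$ equals $\chi_e^*$ and the other equals $\chi_e^*-\eta$. The action changes by
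$$\int\eta\,\bigl(\mathcal H(\tfrac12\varsigma-\chi_e^*)+\log\coth2K_e^*\bigr).$$
The total change at $v$ is thus $\int\eta\,(C_v+\mathcal H\kappa_v)+o(1)$, where $C_v$ is a constant and
$$\kappa_v=\sum_{e\text{ horizontal}}\chi_e+\sum_{e\text{ vertical}}\bigl(\tfrac12\varsigma-\chi_e^*\bigr).$$

Over a period in $y$, the mean of $\chi_e$ is $\theta_e/2\pi$ and the mean of $\chi_e^*$ is $(\pi-\theta_e)/2\pi$. There are exactly two vertical edges, so
$$\bar\kappa_v=\frac{\Theta(v)-2\pi}{2\pi}.$$
By (4.5), Lemma 5 applies with $D=\deg v$ and $\varepsilon=\varepsilon(v)$. We choose $\eta$ accordingly.

*Conclusion.* Do this at every vertex of $S$, in each of the $n$ copies. No gate involves two segments, so the gains add up. Proposition 2 and (4.4) give
$$n\,\mathcal E_k(\Gamma)\ \ge\ \frac n2\cdot\frac{e^{-2-4L}}{128\pi^2(4+L)}\sum_{v\in S}\frac{\varepsilon(v)}{\deg v}\bigl(\Theta(v)-2\pi\bigr)^2-\log2-(m-1)a_k .$$
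Divide by $n$ and let $n\to\infty$.

The ordinary vertices span a loopless planar graph, which can be properly coloured with six colours. Take for $S$ the colour class with the largest sum. We obtain
$$\mathcal E_k(\Gamma)\ge2c_k\sum_{v\text{ ordinary}}\frac{\varepsilon(v)}{\deg v}\bigl(\Theta(v)-2\pi\bigr)^2 .$$
Now apply this inequality to $\Gamma^*$ with the modulus $1/k$. By Lemma 1 and (2.1), it gives the same bound with faces in place of vertices. The average of the two bounds is Theorem 1. $\Box$

### 4.4. Physical interpretation and conclusions

The first consequence is that the free energy detects flatness.

**Corollary 2.** *Consider a doubly periodic cellular decomposition of the plane, without loops or bridges, with periodic positive constants. For every $k>0$, its free energy per fundamental domain is at least (2.5). Equality holds if and only if the model is flat for the modulus $k$.*

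Apply Theorem 1 to the union of the closed faces meeting a large disc. The boundary contributes a vanishing proportion of the terms. In the limit, the free energy exceeds (2.5) by at least the curvature sum over one fundamental domain. So equality forces flatness. The converse is Baxter's formula. $\Box$

For $k=1$, this characterises the flat criticality of [Mer]. For the other moduli, it characterises the massive $Z$-invariant models, with no reference to the star-triangle relation.

For $d=3,4,6$, let $\varphi_d(K)$ be the free energy per site of the hexagonal, square and triangular lattice respectively. Let $d^*=2d/(d-2)$ be the degree of its faces.

**Corollary 3.** *Let $d\in\{3,4,6\}$ and $K>0$. There is $c=c(d,K)>0$ such that every finite connected graph on the sphere, with constant interaction $K$, satisfies*
$$\begin{aligned}\log\frac Z2\ \ge\ &(V-1)\,\varphi_d(K)-K\Bigl(\frac d2(V-1)-E\Bigr)_+\\&+c\sum_v\frac{(\deg v-d)^2}{\deg v}+c\sum_x\frac{(\deg x-d^*)^2}{\deg x},\end{aligned}$$
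*where $v$ runs over the ordinary vertices and $x$ over the ordinary faces.*

Put $\rho=\sinh2K$. As $k\to0$, we have $I_k\to\infty$, so $\theta_k(\rho)\to0$. By (2.1), $\theta_k(\rho)\to\pi$ as $k\to\infty$. We can therefore choose $k$ with $\theta_k(\rho)=2\pi/d$.

The regular lattice is flat for this modulus, so $\varphi_d(K)=a_k+\frac d2f_k(\rho)$. Theorem 1 applied to a single loop gives $0\le f_k(\rho)\le K$. On any graph, the angles are $2\pi/d$ at the vertices and $2\pi/d^*$ at the faces. It remains to substitute these values in Theorem 1. $\Box$

Inequality (1.1) is the case $d=4$. The corollary also gives rigidity. Take planar graphs without loops or bridges, with $V\to\infty$ and average degree tending to $d$. Suppose that $V^{-1}\log Z\to\varphi_d(K)$ for **one** value $K>0$. Then all but $o(V)$ of their vertices have degree $d$, and all but $o(V)$ of their faces have degree $d^*$.

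The Potts and six-vertex models also have local free energies on flat lozenge surfaces, so the excess can be defined for them. One may ask, for example, whether every planar $4$-regular graph with $V$ vertices has at least $(4/3)^{3V/2}$ Eulerian orientations. Our proof uses free fermions through Lemma 2 and does not settle this.
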